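\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{nt}[theorem]{Note}
\newenvironment{note}{\begin{nt}\rm}{\end{nt}}
\newenvironment{defn}{\begin{definition}\rm}{\end{definition}}
\numberwithin{equation}{section}

\def\bQ{{\bf Q}}
\def\bZ{{\bf Z}}
\def\bD{{\bf D}}
\def\bM{{\bf M}}
\def\bY{{\bf Y}}
\def\H{{\rm H}}
\def\cE{{\cal E}}
\def\cL{{\cal L}}
\def\cO{{\cal O}}
\def\cP{{\cal P}}
\def\cR{{\cal R}}
\def\vir{{\rm vir}}
\def\ch{{\rm ch}}
\def\td{{\rm td}}
\def\SW{{\rm SW}}
\def\Res{\mathop{\rm Res}}
\def\RHom{{\rm RHom}}
\def\Eu{{\rm Eu}}
\def\proof{\noindent{\bf Proof:}\ }
\def\done{\hfill$\Box$\medskip}

\title{\bf Elementary Modifications and the Vafa--Witten Formula\\
for Generalized Donaldson Invariants}
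\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Donaldson invariants are integrals of the classes $\mu(\gamma)$ over moduli
spaces of instantons. Kronheimer and Mrowka \cite{km} showed that on a
manifold of simple type they are governed by finitely many basic classes.
Wieczorek \cite{ww} found structure equations that need no such assumption.
His method has two parts. A local geometric operation gives universal
relations, which reduce every insertion to a short list. The universal
coefficients are then read off from the blowup formula of Fintushel and
Stern \cite{fs}.

On an algebraic surface the moduli spaces carry many natural classes besides
the $\mu(\gamma)$, for example their own Chern classes. In 1994 Vafa and
Witten \cite{vw} predicted that the Euler characteristics of these spaces
are also governed by the basic classes, and that they are the coefficients
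of explicit modular forms. In this paper we prove a structure equation for
all such generalized Donaldson invariants in rank two, and we deduce this
prediction from it.

Let $X$ be a smooth complex projective surface with $b_1=0$ and $p_g>0$.
Write $K$ for its canonical class, $e=c_2(X)$ and $\chi=\chi(\cO_X)$. For an
ample class $H$ let $M_n$ be the moduli space of Gieseker semistable sheaves
of rank two with determinant $c_1$ and second Chern class $n$.

\begin{defn}
The triple $(H,c_1,n)$ is {\em admissible} if every sheaf in $M_n$ is stable.
\end{defn}

In this case $M_n$ has a virtual class \cite{mo} of complex dimension
$$d=d(n)=4n-c_1^2-3\chi .$$
Its virtual tangent bundle is $T^\vir=\cO^{\chi}-\RHom_X(\cE,\cE)$, where
$\cE$ is a (possibly twisted) universal sheaf. For $\gamma\in\H^*(X)$ put
$\mu(\gamma)=\int_X\gamma\,\big(c_2(\cE)-\frac14c_1(\cE)^2\big)$.

Let $\SW(a)$ be the Seiberg--Witten invariant of the spin$^c$ structure with
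determinant $2a-K$, with the sign for which $\SW(0)=1$. It is non-zero for
only finitely many $a$, the {\em basic} classes, and these satisfy
$a^2=a\cdot K$. Set
$$\kappa_a=K-2a,\qquad \omega_a=2^{2-\chi+K^2}(-1)^{a\cdot c_1}\SW(a).$$
For the classes $\mu(\gamma)$ the structure equation is Witten's formula:

\begin{theorem}[G\"ottsche, Nakajima, Yoshioka \cite{gny}]\label{witten}
If $(H,c_1,n)$ is admissible and $\alpha\in\H^2(X,\bQ)$, then
$\int_{[M_n]^\vir}\exp\big(\mu(\alpha)+b\,\mu({\rm pt})\big)$ is the
coefficient of $t^d$ in
$$\sum_a\omega_a\exp\Big(\big(\tfrac12\alpha^2+2b\big)t^2+(\kappa_a\cdot\alpha)\,t\Big).$$
\end{theorem}

G\"ottsche and Kool conjectured formulas of the same shape for the virtual
Euler characteristic and $\chi_y$-genus \cite{gk1}, and for the virtual
cobordism class \cite{gk2}. With Williams they did the same for the Verlinde
numbers \cite{gkw}. The first of these is the precise form of the prediction
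of \cite{vw,dps}. They verified the conjectures to finite order in many
examples, using Mochizuki's formula \cite{mo}. Physical derivations of
related formulas are given in \cite{kmm,fm}. Joyce has announced in lectures
a structure theorem in every rank, based on wall-crossing in vertex
algebras. We know of no written proof of the conjectures.

Let $\Lambda$ be a field of characteristic zero. A series
$\phi(z)=1+\phi_1z+\cdots\in\Lambda[[z]]$ defines a multiplicative
characteristic class $\Phi$, whose value on a line bundle is $\phi(c_1)$.
We prove the following.

\begin{theorem}\label{main}
For every multiplicative class $\Phi$ there are series
$A,B,C,F,G,J\in1+t\Lambda[[t]]$, depending only on $\Phi$, with the following
property. For every $X$, every admissible $(H,c_1,n)$ and every
$\alpha\in\H^2(X,\bQ)$, the number
$$\int_{[M_n]^\vir}\Phi(T^\vir)\,e^{\mu(\alpha)}$$
is the coefficient of $t^d$ in
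\begin{equation}\label{structure}
A^{\chi}\,B^{K^2}\,F^{\alpha^2}\,G^{\alpha\cdot K}
\sum_a\omega_a\,C^{\kappa_a\cdot K}\,J^{\kappa_a\cdot\alpha}.
\end{equation}
The series $A,B,F,G$ are even, and $C(t)C(-t)=J(t)J(-t)=1$. If $\phi$ is
even, then $C=G=1$.
\end{theorem}

For the universal genus and $\alpha=0$ this is the cobordism conjecture of
\cite{gk2}. The six series can be computed on a K3 surface and its blowup,
and in this way we obtain the other conjectures. Put
$$\eta(t)=\prod_{k\ge1}(1-t^k),\qquad \theta(t)=\sum_{k\in\bZ}t^{k^2}y^{k/2}.$$

\begin{theorem}\label{explicit}
Let $(H,c_1,n)$ be admissible.
\begin{itemize}
\item[1.] {\rm (The Vafa--Witten formula.)} The normalized virtual genus
$y^{-d/2}\chi^\vir_{-y}(M_n)$ is the coefficient of $t^d$ in
$$\prod_{k\ge1}\Big((1-t^{2k})^{10}(1-t^{2k}y)(1-t^{2k}y^{-1})\Big)^{-\chi}
\left(\frac{\eta(t^4)^2}{\theta(t)}\right)^{K^2}
\sum_a\omega_a\left(\frac{\theta(t)}{\theta(-t)}\right)^{a\cdot K}.$$
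At $y=1$ this is the virtual Euler characteristic of $M_n$.
\item[2.] {\rm (The Verlinde formula.)} For $L\in{\rm Pic}(X)$ the number
$\chi^\vir(M_n,\mu(L))=\int_{[M_n]^\vir}e^{\mu(L)}\td(T^\vir)$ is the
coefficient of $t^d$ in
$$(1-t^2)^{-\chi-(L-K)^2/2}\sum_a\omega_a
\left(\frac{1+t}{1-t}\right)^{\kappa_a\cdot(L-K)/2}.$$
\end{itemize}
\end{theorem}

The proof follows the two-part plan described above. Our local operation is
the elementary modification of a sheaf at a point. It gives universal
relations which replace every multiplicative insertion by one built from the
$\mu(\gamma)$ alone. Theorem \ref{witten}, suitably rewritten, then applies.

The push-forward formulas behind these relations are due to Negu\c t
\cite{ne}. Virtual and derived versions appear in \cite{mmsv,ji}. The
relations are a global form of Nekrasov's $qq$-character equations
\cite{nek}, and we use them as one uses the Dyson--Schwinger equations of a
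matrix model. We treat only the moduli of stable sheaves. The contributions
to the Vafa--Witten partition function from strictly semistable sheaves and
from the monopole branch \cite{tt} are not discussed.

\section{The structure equations for elementary modifications}

In this section we set up the notation and state the universal relations
(Theorem \ref{hecke}). Their proof is in the Appendix. Here and in the next
section we assume that $c_1\cdot H$ is odd. Then every $n$ is admissible,
and stability is the same as slope stability.

Consider the graded polynomial rings
$$\cR=\Lambda[K,e,\alpha,q,p_2,p_3,\ldots],\qquad
\cP=\Lambda[K,e,\alpha,q,p_2],$$
in which the symbols $K,e,\alpha,q,p_k$ have degrees $1,2,1,4,k$. We call the
elements of $\cR$ {\em densities}, and those of $\cP$ {\em primary}
densities. We also use variables $z$, $t$ of degree $1$ and $s$ of degree
$-1$.

A density $g$ defines a class on each $M_n\times X$. Namely, $K,e,\alpha$
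are pulled back from $X$, $q=t^4$, and
$$\ch(\cE)\,e^{-c_1(\cE)/2}=2+\sum_{k\ge2}\frac{p_k}{k!}.$$
We write $\int g$ for the push-forward of this class to $M_n$. With
$u=-p_2/2$ we have $\mu(\gamma)=\int\gamma u$. If $c$ is a product of such
integrals, put
$$\bD(c)=\sum_{n\in\bZ}t^{d(n)}\int_{[M_n]^\vir}c .$$
This is a polynomial in $t$. We extend $\bD$ to power series in $s$ term by
term.

By the Grothendieck--Riemann--Roch theorem $\ch_k(T^\vir)=\int\tau_k$ for
$k\ge1$, where $\tau_k$ is the part of degree $k+2$ of
$$-\Big(2+\sum\frac{p_j}{j!}\Big)\Big(2+\sum\frac{(-1)^jp_j}{j!}\Big)
\Big(1-\frac K2+\frac{K^2+e}{12}\Big).$$
In particular $\tau_1=-2Ku$, that is, $c_1(T^\vir)=-2\mu(K)$. Write
$\log\phi(z)=\sum l_kz^k/k!$ and set
\begin{equation}\label{theta}
\Theta_\Phi=s\alpha u+\sum_{k\ge1}l_ks^k\tau_k\ \in\ s\cR[[s]].
\end{equation}
This element is homogeneous of degree two, and
\begin{equation}\label{generating}
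\bD\big(e^{\int\Theta_\Phi}\big)=\sum_n(st)^{d(n)}
\int_{[M_n]^\vir}\Phi(T^\vir)\,e^{\mu(\alpha)}.
\end{equation}

To state the relations, let
$$Y(z)=z^2\exp\Big(-\sum_{k\ge2}\frac{p_k}{kz^k}\Big).$$
All functions of $z$ are expanded in descending powers of $z$, and $\Res$
denotes the coefficient of $z^{-1}$. Let $\epsilon_1,\epsilon_2$ be formal
roots with $\epsilon_1+\epsilon_2=-K$ and $\epsilon_1\epsilon_2=e$. Define
polynomials $d_k(z)$ in $z,K,e$ by
$$e\,d_k(z)=z^k-(z-\epsilon_1)^k-(z-\epsilon_2)^k+(z-\epsilon_1-\epsilon_2)^k .$$
Let $T$ be the endomorphism of the ring $\cR[z]$ which sends $p_k$ to
$p_k-e\,d_k(z)$ and fixes the other generators. Put $\delta=(T-1)/e$.

\begin{theorem}\label{hecke}
For $\Theta\in s\cR[[s]]$ and $f\in\cR[z][[s]]$ define
$$S_\Theta(f)=\Res\left(f\,Y(z+K)+q\,\frac{T(f)\,e^{\delta\Theta}}{Y(z)}\right)
\ \in\ \cR[[s]].$$
Then
$$\bD\Big(e^{\int\Theta}\int S_\Theta(f)\Big)=0 .$$
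\end{theorem}

Let $Y_j$ be the coefficient of $z^{-j}$ in $Y(z+K)$. The first two are
$$Y_1=-\frac{p_3}{3},\qquad Y_2=\frac{Kp_3}{3}+\frac{p_2^2}{8}-\frac{p_4}{4}.$$

\begin{cor}\label{low}
If $d(n)=2$, then the classes $\int Kp_3$ and $\int(2p_4-p_2^2)$ vanish on
$[M_n]^\vir$.
\end{cor}
\proof Take $\Theta=0$. Then $S_0(K)=KY_1$ and $S_0(z)=Y_2+q$, and
$\int q=0$. \done

\section{Auxiliary lemmas}

The first lemma is a division algorithm modulo the relations of Theorem
\ref{hecke}.

\begin{lemma}\label{division}
Let $\Theta\in s\cR[[s]]$ be homogeneous of degree two. There is a linear
operator $P_\Theta$, independent of $X$, which takes each homogeneous
$g\in\cR[[s]]$ to an element of $\cP[[s]]$ of the same degree and satisfies
$$\bD\Big(e^{\int\Theta}\int g\Big)=\bD\Big(e^{\int\Theta}\int P_\Theta g\Big).$$
It commutes with multiplication by $s$ and $\alpha$, and it is the identity on
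primary elements. Modulo $s^k$ it depends only on $\Theta$ modulo $s^k$.
The same holds if $\Theta$ depends polynomially on a parameter.
\end{lemma}
\proof
We have $Y_j=-p_{j+2}/(j+2)$ plus a polynomial in $K,p_2,\ldots,p_{j+1}$.
Therefore $\cR=\cP[Y_1,Y_2,\ldots]$. Let $\rho:\cR\to\cP$ be the
$\cP$-algebra map that kills every $Y_j$. Define a $\cP$-linear map
$\sigma:\cR\to\cR[z]$ as follows. Put $\sigma(1)=0$. For any other monomial
$m$ in the $Y_j$ put $\sigma(m)=z^{j-1}m/Y_j$, where $j$ is the least index
that occurs in $m$. Then $g=\rho g+\Res\big(\sigma(g)Y(z+K)\big)$, and so
$$g=\rho g+S_\Theta(\sigma g)+Ng,\qquad
Ng=-q\Res\frac{T(\sigma g)\,e^{\delta\Theta}}{Y(z)}.$$
The operator $N$ preserves degree and raises the order in $q$. In a
homogeneous element of given degree, the coefficient of each power of $s$
involves only boundedly many powers of $q$. Hence $g'=\sum_{i\ge0}N^ig$
converges in $\cR[[s]]$, and
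$$g=\rho g'+S_\Theta(\sigma g').$$
Put $P_\Theta g=\rho g'$ and apply Theorem \ref{hecke}. The other properties
are clear from the formula.
\done

Next we rewrite Theorem \ref{witten} so that it treats all of $\H^*(X)$
alike, including the class $\mu(1)$, which records the instanton number. Let
${\bf A}(X)$ be the symmetric algebra on symbols $\mu(\gamma)$ that are linear
in $\gamma\in\H^*(X)$. Put
$$w_1=2t^2+t\kappa+\frac{K^2+e}{16},\qquad
w_m=2^{2-m}t^2+4^{1-m}t\kappa\quad(m\ge2).$$
For a basic class $a$ substitute $\kappa=\kappa_a$ and define a linear map
$\bD_a:{\bf A}(X)\to\Lambda[t]$ by
\begin{equation}\label{wick}
\bD_a\big(\mu(\gamma_1)\cdots\mu(\gamma_m)\big)=
\sum_{\pi}\ \prod_{I\in\pi}\ \int_X w_{|I|}\prod_{i\in I}\gamma_i ,
\end{equation}
where $\pi$ runs over the partitions of $\{1,\ldots,m\}$. Let $\Pr$ be the
operator that keeps the powers of $t$ whose exponent is congruent to
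$-c_1^2-3\chi$ modulo $4$.

\begin{lemma}\label{local}
On ${\bf A}(X)$ we have $\bD=\Pr\sum_a\omega_a\bD_a$.
\end{lemma}
\proof
It is enough to test both sides on $e^{\mu(\gamma)}$, where
$\gamma=b_0+\alpha+b\cdot{\rm pt}$. By (\ref{wick}) and Noether's formula,
\begin{align*}
\log\bD_a\big(e^{\mu(\gamma)}\big)
&=\int_X\Big(4t^2e^{\gamma/2}+4t\kappa_ae^{\gamma/4}+\frac{K^2+e}{16}\,\gamma\Big)\\
&=\big(\tfrac12\alpha^2+2b\big)\big(te^{b_0/4}\big)^2
+(\kappa_a\cdot\alpha)\,te^{b_0/4}+\tfrac34\chi b_0 .
\end{align*}
So $b_0$ multiplies the coefficient of $t^d$ by $e^{b_0(d+3\chi)/4}$. On the
other hand $\mu(1)=(d+3\chi)/4$ on $M_n$. The lemma now follows from Theorem
\ref{witten}.
\done

Since $X$ has no odd cohomology, the K\"unneth formula expresses
$\int\gamma u^j$ as an element of ${\bf A}(X)$. It is
$\sum\mu(\gamma^{(1)})\cdots\mu(\gamma^{(j)})$, where
$\sum\gamma^{(1)}\otimes\cdots\otimes\gamma^{(j)}$ is the push-forward of
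$\gamma$ along the diagonal $X\to X^j$. Thus $\bD_a$, extended linearly over
$q=t^4$, can be applied to products of integrals of primary densities.

\begin{lemma}\label{graphs}
Let $\Pi\in s\cP[[s]]$ be homogeneous of degree two. There is an element
$$\Xi\in s\,\Lambda[K,e,\alpha,\kappa,t][[s]],$$
depending only on $\Pi$, such that for every $X$ and $a$
$$\bD_a\big(e^{\int\Pi}\big)=\exp\int_X\Xi\big|_{\kappa=\kappa_a}.$$
With $\deg\kappa=1$ it is homogeneous of degree two, and it is invariant under
$(\kappa,t)\mapsto(-\kappa,-t)$.
\end{lemma}
\proof
Write $\Pi=\sum_j\gamma_ju^j$ with $\gamma_j\in s\Lambda[K,e,\alpha,q][[s]]$.
Expand the exponential and apply (\ref{wick}). The result is a sum over
bipartite graphs. There is a black vertex with label $\gamma_j$ for each
factor $\int\gamma_ju^j$, and a white vertex with label $w_{|I|}$ for each
block $I$. Each factor $u$ gives an edge from its black vertex to its block.

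To evaluate a graph, take one copy of $X$ for each vertex, and integrate the
product of the labels and of one diagonal class for each edge. This value is
multiplicative under disjoint union. By the exponential formula, the logarithm
of the sum is the sum over connected graphs, with the usual symmetry factors.

In a connected graph with first Betti number $h$, the edges of a spanning tree
identify all the copies of $X$. Each of the other $h$ edges contributes the
self-intersection $e$ of the diagonal. So the value of the graph is
$$\int_Xe^h\prod(\hbox{labels}).$$
Let $\Xi$ be the weighted sum of these integrands. Only finitely many graphs
contribute to each power of $s$. As $\deg\gamma_j=2-2j$ and $\deg w_m=2$, a
graph with $V$ vertices and $E$ edges has an integrand of degree
$2h+2V-2E=2$. Finally, $q$ and all the $w_m$ are invariant under
$(\kappa,t)\mapsto(-\kappa,-t)$.
\done

The last lemma will be used to count blowups.

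\begin{lemma}\label{poly}
Let $c\in\Lambda[[v]]$ with $c(0)\ne0$.
\begin{itemize}
\item[1.] If $g\in\Lambda((v))[N]$, then each coefficient of $c^Ng(N)$ equals
$c(0)^N$ times a polynomial in $N$, for all integers $N\ge0$.
\item[2.] If $c=c_++c_-$ with $c_\pm\in\Lambda((v))$, and
$Q\in\Lambda((v))[N,j]$, then there is $g\in\Lambda((v))[N]$ with
$\sum_j\binom Njc_+^{N-j}c_-^{j}\,Q(N,j)=c^Ng(N)$ for all $N\ge0$.
\end{itemize}
\end{lemma}
\proof
For the first part write $c^N=c(0)^N\sum_i\binom Ni\big(c/c(0)-1\big)^i$. For
the second, expand $Q$ in the polynomials $\binom jk$ and use
$\sum_j\binom Nj\binom jkc_+^{N-j}c_-^j=\binom Nkc_-^kc^{N-k}$.
\done

\section{The structure equation for multiplicative classes}

\noindent{\bf Proof of Theorem \ref{main}:}
The argument has three steps.
\begin{enumerate}
\item When $c_1\cdot H$ is odd, $\Theta_\Phi$ can be replaced by a universal
primary density.
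\item The theorem holds when $c_1\cdot H$ is odd.
\item The theorem for the blowups of $X$ implies the theorem for $X$.
\end{enumerate}

\noindent{\bf Step 1.}
Write $\Theta=\Theta_\Phi$. We deform $\Theta$ to a primary density without
changing (\ref{generating}). Consider the equation
\begin{equation}\label{flow}
\frac{d\Pi_r}{dr}=P_{\Theta_r}(\Theta),\qquad \Pi_0=0,\qquad
\hbox{where }\Theta_r=(1-r)\Theta+\Pi_r .
\end{equation}
As $\Theta$ is divisible by $s$, the right side modulo $s^{k+1}$ depends only
on $\Pi_r$ modulo $s^k$. So (\ref{flow}) has a unique solution
$\Pi_r\in s\cP[r][[s]]$. It is homogeneous of degree two and independent of
$X$. By Lemma \ref{division},
$$\frac d{dr}\,\bD\big(e^{\int\Theta_r}\big)=
\bD\Big(e^{\int\Theta_r}\int\big(P_{\Theta_r}(\Theta)-\Theta\big)\Big)=0 .$$
Hence the primary density $\Pi=\Pi_1$ satisfies
$\bD(e^{\int\Theta})=\bD(e^{\int\Pi})$.

\medskip
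\noindent{\bf Step 2.}
Since $\Pr$ commutes with multiplication by $q$, Lemmas \ref{local} and
\ref{graphs} give
$$\bD\big(e^{\int\Theta}\big)=
\Pr\sum_a\omega_a\exp\int_X\Xi\big|_{\kappa=\kappa_a}.$$
The monomials of $\Xi$ that survive integration over $X$ are
$$e,\quad K^2,\quad \kappa^2,\quad \alpha^2,\quad \alpha K,\quad
\kappa K,\quad \kappa\alpha .$$
By homogeneity, the coefficient of each is a power series in $st$ with no
constant term. We may therefore put $s=1$. Substitute $\kappa_a^2=K^2$ and
$e=12\chi-K^2$, and exponentiate. By (\ref{generating}) this gives
(\ref{structure}).

The symmetry in Lemma \ref{graphs} shows that the first five coefficients are
even in $t$ and the last two are odd. This is the stated parity of the six
series. If $\phi$ is even, then $\Theta$ is invariant under
$(s,\alpha)\mapsto(-s,-\alpha)$, and by construction so are $\Pi$ and $\Xi$.
The coefficient of $\kappa K$ is then also even, and that of $\alpha K$ is
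also odd. So both vanish, and $C=G=1$.

Modulo $s^2$ the density $\Theta=s(\alpha-2\phi_1K)u$ is already primary.
Hence $\Xi=s(\alpha-2\phi_1K)w_1$ modulo $s^2$, and
\begin{equation}\label{first}
C=1-2\phi_1t+O(t^2),\qquad J=1+t+O(t^2).
\end{equation}

\medskip
\noindent{\bf Step 3.}
Now let $(H,c_1,n)$ be any admissible triple. Tensoring with a power of $H$
changes neither the integral, nor $d$, nor (\ref{structure}). So we may assume
that the sheaves $E\in M_n$ have $\chi(E)>0$, and that $c_1\cdot H$ is larger
than $2K\cdot H$ and than $2a\cdot H$ for every basic class $a$.

Under these conditions Mochizuki's formula (\cite[Theorem 7.5.2]{mo}, in the
form given in \cite{gk1}) says that the integral in Theorem \ref{main} is the
coefficient of $v^0$ in
\begin{equation}\label{mochizuki}
-2^{1-\chi(E)}\sum_a\SW(a)\sum_{n_1+n_2=n-a\cdot(c_1-a)}\
\int_{X^{[n_1]}\times X^{[n_2]}}\Psi_a .
\end{equation}
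Here ${\bf v}$ is a character of ${\bf C}^*$ with first Chern class $v$, the
sheaves $\cE_1={\cal I}_1(a)\otimes{\bf v}^{-1}$ and
$\cE_2={\cal I}_2(c_1-a)\otimes{\bf v}$ are twists of the universal ideal
sheaves, and
$$\Psi_a=\frac{\Phi(T^\vir)e^{\mu(\alpha)}\big|_{\cE=\cE_1\oplus\cE_2}\cdot
\Eu\big(\cO(a)^{[n_1]}\big)\,\Eu\big(\cO(c_1-a)^{[n_2]}\otimes{\bf v}^2\big)}
{(2v)^{n_1+n_2-\chi}\,
\Eu\big(-\RHom_X(\cE_1,\cE_2)-\RHom_X(\cE_2,\cE_1)\big)} .$$
Put $\xi=c_1-2a$. For $n_1=n_2=0$ the class $\Psi_a$ reduces to
$$\Psi_a^0=(2v)^\chi\left(\frac{2v}{\phi(2v)}\right)^{\chi(\xi)}
\left(\frac{-2v}{\phi(-2v)}\right)^{\chi(-\xi)}e^{-v\,\alpha\cdot\xi}.$$
By the universality theorem of Ellingsrud, G\"ottsche and Lehn \cite{egl},
applied to products of Hilbert schemes as in \cite{gny,gk1}, the integral of
$\Psi_a/\Psi_a^0$ is a polynomial in $e$ and the intersection numbers of
$K,a,c_1,\alpha$. Its coefficients lie in $\Lambda((v))$ and depend only on
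$n_1$, $n_2$ and $\Phi$.

Let $X_N$ be the blowup of $X$ at $N$ distinct points, with exceptional curves
$E_i$. Choose a rational number $\lambda\neq2\phi_1$ and put
$$\hat c_1=c_1+\sum E_i,\qquad \hat\alpha=\alpha+\lambda\sum E_i .$$
For $N\ge1$ use a polarization $\hat H=mH-\sum m_iE_i$, where the $m_i$ are
positive with odd sum, and $m$ is large and even. Then $\hat c_1\cdot\hat H$
is odd. The hypotheses of Mochizuki's formula still hold, and $\chi(E)$ is
unchanged. The virtual dimension is $d+N$.

Let ${\cal L}(N)$ be the integral for $(X_N,\hat c_1,n,\hat\alpha)$, and let
${\cal S}(N)$ be the coefficient of $t^{d+N}$ in the corresponding series
(\ref{structure}). By Step 2, ${\cal L}(N)={\cal S}(N)$ for all $N\ge1$. We
need this for $N=0$. It is enough to show that, for all $N\ge0$, each of the
two is $(2\phi_1-\lambda)^N$ times a polynomial in $N$.

The basic classes of $X_N$ are $\hat a=a+\sum_{i\in I}E_i$ for
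$I\subset\{1,\ldots,N\}$, and $\SW(\hat a)=\SW(a)$. Hence each blowup
multiplies (\ref{structure}) by
$$\tfrac12B^{-1}F^{-\lambda^2}G^{-\lambda}
\big(C^{-1}J^{-\lambda}-CJ^{\lambda}\big)=(2\phi_1-\lambda)\,t+O(t^2),$$
where we used (\ref{first}). Part 1 of Lemma \ref{poly} proves the claim for
${\cal S}$.

For ${\cal L}$, note that $\hat a\cdot(\hat c_1-\hat a)=a\cdot(c_1-a)$. So the
same pairs $(n_1,n_2)$ occur in (\ref{mochizuki}) for every $N$ and $I$. All
the intersection numbers are affine functions of $N$ and $j=|I|$. By the
Riemann--Roch theorem, $\Psi^0_{\hat a}=\Psi_a^0\,c_+^{N-j}c_-^{j}$, where
$$c_+=-\frac{\phi(-2v)\,e^{\lambda v}}{2v},\qquad
c_-=\frac{\phi(2v)\,e^{-\lambda v}}{2v}.$$
The sum $c_++c_-$ is a power series with constant term $2\phi_1-\lambda$. Thus
Lemma \ref{poly} proves the claim for ${\cal L}$ as well.
\done

\noindent{\bf Proof of Theorem \ref{explicit}:}
We evaluate the universal series on a K3 surface $X$ and on its blowup
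$\hat X$, with exceptional curve $E$. Take $X$ elliptic with a section, and
let $c_1$ be the class of the section, or of the section plus a fiber. Choose
$H$ with $c_1\cdot H$ odd. In this way every even $d\ge0$ occurs. We use three
known facts.

(a) The space $M_n$ is smooth and deformation equivalent to $X^{[d/2]}$
\cite{yo}. By \cite{gs}, the number $y^{-d/2}\chi_{-y}(M_n)$ is the
coefficient of $t^d$ in
$$Z(t)=\prod_{k\ge1}(1-t^{2k})^{-20}(1-t^{2k}y)^{-2}(1-t^{2k}y^{-1})^{-2}.$$

(b) The number $\chi(M_n,\mu(L))$ is the coefficient of $t^d$ in
$(1-t^2)^{-2-L^2/2}$ (see \cite{gnyk} and \cite[Lemma 5.1]{egl}).

(c) Let $\varepsilon\in\{0,1\}$. On $\hat X$ use the determinant
$c_1+\varepsilon E$ and the polarization $mH-E$ with $m\gg0$. The series
$\sum_nt^{d}y^{-d/2}\chi_{-y}$ for these moduli spaces is the one for
$(X,c_1)$ multiplied by
$$\beta_\varepsilon=\eta(t^4)^{-2}\sum_{k\equiv\varepsilon\ ({\rm mod}\ 2)}t^{k^2}y^{k/2}.$$
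This is the blowup formula of \cite{lq,go}. These moduli spaces are smooth of
the expected dimension, so virtual and ordinary genera agree. Indeed, away
from $E$ a trace-free map ${\cal F}\to{\cal F}\otimes K_{\hat X}$ is a
trace-free endomorphism of a stable sheaf on $X$, and so it is zero. (The
formula is proved for virtual genera on all surfaces in \cite{klt}.)

\medskip
\noindent 1. By \cite{fg}, $\chi^\vir_{-y}$ is the integral of the
multiplicative class with series
$$\frac{z\,\big(1-ye^{-(1-y)z}\big)}{1-e^{-(1-y)z}} .$$
This series has coefficients in $\bQ[y]$ and equals $1+z$ at $y=1$. The
normalization by $y^{-d/2}$ only rescales $z$. Apply Theorem \ref{main} with
$\alpha=0$. On $X$ the only basic class is $0$, and $\omega_0=1$. So (a) gives
$A^2=Z$.

On $\hat X$ the basic classes are $0$ and $E$, and (\ref{structure}) becomes
$Z\,b_\varepsilon$, where
$$b_\varepsilon=\tfrac12B^{-1}\big(C^{-1}+(-1)^\varepsilon C\big).$$
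The series $Zb_\varepsilon$ has the parity of $\varepsilon$, and all exponents
in $\beta_\varepsilon$ are congruent to $\varepsilon$ modulo $4$. Our two
choices of $c_1$ cover both residues modulo $4$ of that parity. So (c) gives
$b_\varepsilon=\beta_\varepsilon$. Adding and subtracting, we get
$$BC=\frac{\eta(t^4)^2}{\theta(t)},\qquad C^{-2}=\frac{\theta(t)}{\theta(-t)} .$$
Since $B^{K^2}C^{\kappa_a\cdot K}=(BC)^{K^2}(C^{-2})^{a\cdot K}$, the formula
follows.

\medskip
\noindent 2. We have $\td=e^{c_1/2}\hat A$ and $c_1(T^\vir)=-2\mu(K)$. So we
apply Theorem \ref{main} with $\Phi=\hat A$ and $\alpha=L-K$. The series
$\phi$ is even, hence $C=G=1$. From (b) we get $A=(1-t^2)^{-1}$ and
$F=(1-t^2)^{-1/2}$.

On $\hat X$ take $L=0$, so that $\alpha=-E$. The integral is then the genus
$\chi_{0}$. Undo the normalization in (c) by $t\mapsto ty^{1/2}$ and put
$y=0$. The factor $\beta_\varepsilon$ becomes $t^\varepsilon$. Arguing as
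before, we obtain
$$\tfrac12(BF)^{-1}\big(J+(-1)^\varepsilon J^{-1}\big)=t^\varepsilon .$$
Hence $J^2=(1+t)/(1-t)$ and $BF=(1-t^2)^{-1/2}$, so $B=1$.
\done

\begin{note}
The relations of Theorem \ref{hecke} compute the universal series to any order
without the facts (a)--(c), and this gives a check. Let $d=2$. By Corollary
\ref{low}, the class $c_2(T^\vir)$ has the same integral as
$$2\mu(K)^2+\tfrac43\int u^2-4\chi\,\mu({\rm pt}).$$
Under $\bD_a$ the classes $\mu(K)^2$, $\int u^2$ and $\mu({\rm pt})$ go to
$t^2$ times $K^2+(\kappa_a\cdot K)^2$, $15\chi$ and $2$. So the virtual Euler
characteristic is
$$\sum_a\omega_a\big(12\chi+2K^2+2(\kappa_a\cdot K)^2\big).$$
This agrees with Theorem \ref{explicit}, which at $y=1$ has $A=1+12t^2+\cdots$,
$B=1+2t^2+\cdots$ and $\log C=-2t+O(t^3)$.
\end{note}

\appendix
\section{Appendix: The proof of Theorem \ref{hecke}}

\subsection{Review of the derived moduli spaces}

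Recall that $c_1\cdot H$ is odd. Fix a line bundle of class $c_1$. Let $\bM_n$
be the derived stack of slope stable sheaves of rank two with $c_2=n$,
together with an isomorphism of their determinant with this line bundle
\cite{stv}. It is quasi-smooth, with tangent complex $\RHom_X(\cE,\cE)_0[1]$.
Its truncation is a $\mu_2$-gerbe over $M_n$. A virtual class depends only on
the underlying space and the $K$-class of the virtual tangent bundle
\cite{si}, so $[\bM_n]^\vir$ is the pull-back of $[M_n]^\vir$. Integrals over
$\bM_n$ are thus half of those over $M_n$. This factor is the same for all $n$
and we ignore it.

A torsion-free sheaf on $X$ has projective dimension at most one. Therefore
the universal sheaf on $\bM_n\times X$ has a resolution $W\to V$ by vector
bundles, with ${\rm rk}\,V={\rm rk}\,W+2$. (Take for $V$ the sections of
$\cE(mH)$ along $X$, twisted by $-mH$, with $m\gg0$.) Let $v_i$ and $w_j$ be
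the Chern roots of $V$ and $W$, each shifted by $-c_1/2$. By the definition of
the $p_k$,
\begin{equation}\label{roots}
Y(z)=\frac{\prod_i(z-v_i)}{\prod_j(z-w_j)} .
\end{equation}

We shall use one general property of virtual classes \cite{kh}. The virtual
class of the derived zero locus of a section of a vector bundle pushes forward
to the cap product of the Euler class with the ambient virtual class.

\subsection{The two projections}

Let $\bY$ be the derived stack of exact triangles
\begin{equation}\label{triangle}
\cE'\longrightarrow\cE\longrightarrow\Gamma_*\cL .
\end{equation}
Here $\cE$ is a family in $\bM_n$, $\Gamma$ is the graph of a map from the base
to $X$, $\cL$ is a line bundle on the base, and the second arrow is non-zero
at every closed point.

The sheaf $\Gamma_*\cL$ is pulled back from the smooth stack
$B{\bf G}_m\times X\times X$, where it is supported in codimension two. So its
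determinant is canonically trivial, and $\cE'$ has the same determinant as
$\cE$. At each closed point the two sheaves have the same double dual, so one
is slope stable exactly when the other is. We obtain maps
$$\bM_n\times X\ \stackrel{\pi}{\longleftarrow}\ \bY\
\stackrel{\pi'}{\longrightarrow}\ \bM_{n+1}\times X .$$
Put $\ell=c_1(\cL)-c_1/2$, with the class $c_1$ pulled back from $X$.

\begin{lemma}[compare \cite{ne,mmsv,ji}]\label{push}
The stack $\bY$ is quasi-smooth and proper, and for every polynomial $h(z)$
\begin{align*}
\pi_*\big(h(\ell)\cap[\bY]^\vir\big)&=
\Res\frac{h(z)}{Y(z)}\cap[\bM_n\times X]^\vir,\\
\pi'_*\big(h(\ell)\cap[\bY]^\vir\big)&=
-\Res\big(h(z)Y(z+K)\big)\cap[\bM_{n+1}\times X]^\vir .
\end{align*}
\end{lemma}
\proof
The triangle (\ref{triangle}) is determined by its second arrow, that is, by a
nowhere zero map $\Gamma^*\cE\to\cL$. So $\bY$ is the derived zero locus of
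$W\to\cL$ on the bundle of rank one quotients $V\to\cL$. The Euler class is
$\prod_j(\ell-w_j)$. On that projective bundle a polynomial $g(\ell)$ pushes
forward to $\Res\big(g(z)/\prod_i(z-v_i)\big)$. With (\ref{roots}) this gives
the first formula.

The triangle is also determined by $\cE'$ and the connecting map
$\Gamma_*\cL\to\cE'[1]$. An extension of a skyscraper sheaf of length one by a
torsion-free sheaf is torsion-free exactly when it does not split. So the
condition on the connecting map is that it be nowhere zero. By Grothendieck
duality $\Gamma^!\cE'=\Gamma^*\cE'\otimes K^{-1}[-2]$, and the connecting map is
the same as a map
$$\cL\otimes K\longrightarrow\Gamma^*\cE'[-1].$$
Let $W'\to V'$ be the resolution on $\bM_{n+1}\times X$, with shifted roots
$w'_j$, $v'_i$, and let $k={\rm rk}\,W'$. Then $\bY$ is the derived zero locus
of $\cL\otimes K\to V'$ on the bundle of lines $\cL\otimes K\subset W'$. With
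$\nu=\ell+K$, the Euler class is $(-1)^{k+2}\prod_i(\nu-v'_i)$. A polynomial
$g(\nu)$ pushes forward to $(-1)^{k-1}\Res\big(g(z)/\prod_j(z-w'_j)\big)$. So
$h(\ell)$ pushes forward to $-\Res\big(h(z-K)Y(z)\big)$. Since $\Res$ is
invariant under translation of $z$, this is the second formula.

Both computations concern the same derived stack, and hence the same virtual
class.
\done

\subsection{Completion of the proof of Theorem \ref{hecke}}

For a density $g$ let $g(\cE)$ and $g(\cE')$ be the classes that it defines on
$\bY\times X$. The Grothendieck--Riemann--Roch theorem for the diagonal of $X$
gives
$$\ch(\Gamma_*\cL)\,e^{-c_1/2}=\Gamma_*\left(e^{\ell}\,
\frac{(1-e^{-\epsilon_1})(1-e^{-\epsilon_2})}{\epsilon_1\epsilon_2}\right).$$
By (\ref{triangle}) it follows that $p_k(\cE')=p_k(\cE)-\Gamma_*d_k(\ell)$.
The normal bundle of $\Gamma$ has Euler class $e$. Thus
$\Gamma_*b\cdot\Gamma_*b'=\Gamma_*(e\,bb')$, and for every density $g$
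$$g(\cE')=g(\cE)+\Gamma_*\big(\pi^*(\delta g)|_{z=\ell}\big).$$
Integrating over $X$, and restricting to $\Gamma$, we get
\begin{equation}\label{change}
\int g(\cE')=\int g(\cE)+\pi^*(\delta g)|_{z=\ell},\qquad
\pi'^*g=\pi^*(Tg)|_{z=\ell}.
\end{equation}

Now integrate the class
$$\exp\Big(\int\Theta(\cE')\Big)\cdot(\pi'^*f)|_{z=\ell}$$
over $[\bY]^\vir$. We do this separately in each order in $s$, so only
polynomials in $\ell$ occur. Pushing forward by $\pi'$ and using Lemma
\ref{push}, we get
$$-\int_{[\bM_{n+1}]^\vir}e^{\int\Theta}\int\Res\big(f\,Y(z+K)\big).$$
Using (\ref{change}) and pushing forward by $\pi$ instead, we get
$$\int_{[\bM_n]^\vir}e^{\int\Theta}\int\Res\frac{T(f)\,e^{\delta\Theta}}{Y(z)} .$$
These two numbers are equal. Multiply them by $t^{d(n+1)}=q\,t^{d(n)}$ and sum
over $n\in\bZ$. The result is
$\bD\big(e^{\int\Theta}\int S_\Theta(f)\big)=0$.
\done

\end{document}
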